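# On asymptotic stability in energy space of moving ground states of generic NLS in 2D

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a generic nonlinearity, all but countably many of the ground states of the NLS in the plane that satisfy the usual conditions for orbital stability are asymptotically stable in $H^1$. The perturbation needs no symmetry, any number of internal modes is allowed, and neither spectral conditions nor the Fermi Golden Rule are assumed. We prove Strichartz and smoothing estimates for the linearization along a trajectory whose velocity has small total variation. We then show that the spectral conditions and the Fermi Golden Rule are generic.

## §1 Introduction

We study the solutions of
$$iu_t+\Delta u+\beta(|u|^2)u=0,\qquad (t,x)\in\mathbb R\times\mathbb R^2,\qquad u(0)=u_0\in H^1,\tag{1.1}$$
that start near a ground state. Fix $p_0\ge1$. Our standing hypotheses are the following.

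**(H1)** $\beta\in C^\infty([0,\infty),\mathbb R)$ and $\beta(0)=0$.

**(H2)** $|\beta(s)|+|\beta'(s)|=o(s^{p_0})$ as $s\to\infty$.

**(H3)** $\omega>0$, and $\phi\in H^2$ is a positive radial solution of $\Delta\phi-\omega\phi+\beta(\phi^2)\phi=0$ with $\phi'(r)<0$ for $r>0$.

**(H4)** On radial functions, $L_+=-\Delta+\omega-\beta(\phi^2)-2\beta'(\phi^2)\phi^2$ is invertible and has exactly one negative eigenvalue.

**(H5)** Along the local branch $\phi_\omega$ given by (H4), $\frac d{d\omega}\|\phi_\omega\|_{L^2}^2>0$.

The functions satisfying (H1)–(H2) form a separable Fréchet space $\mathcal B$, with seminorms $\sup(1+s)^{-p_0}(|\beta|+|\beta'|)$ and $\|\beta\|_{C^k[0,k]}$. Hypotheses (H3)–(H5) are the classical conditions for orbital stability, and they persist under perturbations of $\beta$.

We call $(\omega,\phi)$ *asymptotically stable* if there are $\epsilon_0,C>0$ with the following property. If $\epsilon=\|u_0-\phi\|_{H^1}<\epsilon_0$, then $u$ is global, and there are $\omega_+$, $v_+\in\mathbb R^2$, $h_+\in H^1$ and $C^1$ functions $\theta(t),y(t)$ such that
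$$|\omega_+-\omega|+|v_+|+\|h_+\|_{H^1}\le C\epsilon,\qquad y(t)/t\to2v_+,$$
$$\lim_{t\to+\infty}\big\|u(t)-e^{i\theta(t)+iv_+\cdot(x-y(t))}\phi_{\omega_+}(x-y(t))-e^{it\Delta}h_+\big\|_{H^1}=0 .$$

**Theorem 1.1.** *There is a dense $G_\delta$ set $\mathcal G\subset\mathcal B$ such that, for $\beta\in\mathcal G$, all but countably many of the pairs $(\omega,\phi)$ satisfying (H3)–(H5) are asymptotically stable. On each branch of such pairs, the excluded frequencies lie in a relatively closed countable set.*

The proof goes through conditions on the linearization
$$H=H_0+V[\beta],\qquad H_0=\sigma_3(-\Delta+\omega),\qquad V[\beta]=-\sigma_3\begin{pmatrix}\beta+s\beta'&s\beta'\\ s\beta'&\beta+s\beta'\end{pmatrix}\Big|_{s=\phi^2},\tag{1.2}$$
where $\sigma_3=\operatorname{diag}(1,-1)$.

**(H6)** The equation $H\xi=\omega\xi$ has no nonzero bounded solution.

**(H7)** $H$ has no eigenvalue in $(\omega,\infty)$.

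The operator $H$ preserves each *sector* $\{\xi(r)e^{i\ell\vartheta}\}$, $\ell\in\mathbb Z$. Under (H6) it has finitely many eigenvalues in $(0,\omega)$ (see §6). We list those in the sectors $\ell\ge0$, with multiplicity, as $\lambda=(\lambda_1,\dots,\lambda_n)$. The corresponding eigenfunctions are $\xi_j(r)e^{i\ell_j\vartheta}$ with $\xi_j$ real.

**(H8)** $\mu\cdot\lambda\notin\{0,\omega\}$ for all $\mu\in\mathbb Z^n\setminus\{0\}$ with $\sum|\mu_j|\lambda_j\le4\omega$.

**(H9)** The finitely many Fermi Golden Rule (FGR) coefficients (2.2) are nonzero.

Theorem 1.1 is the combination of the next two results.

**Theorem 1.2.** *Under (H1)–(H9), $(\omega,\phi)$ is asymptotically stable.*

**Proposition 1.3.** *Let $\mathcal T\subset\mathcal B\times\mathbb R\times H^2$ be the set of triples $(\beta,\omega,\phi)$ satisfying (H1)–(H5). The triples that also satisfy (H6)–(H9) form an open subset of $\mathcal T$, which is dense even when $\omega$ is kept fixed. For $\beta$ in a dense $G_\delta$ subset of $\mathcal B$, only countably many triples $(\beta,\omega,\phi)\in\mathcal T$ lie outside it.*

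The closest earlier result is due to Cuccagna and Tarulli [CT], who build on [M, GS, CM]. They treat even data and one simple internal mode, and they assume the spectral conditions and the FGR. The damping of internal modes by radiation was first used in this setting in [BP]. In dimension 3, arbitrary internal modes were treated in [Cu1] and translations in [Cu2, B, CMa2], again under spectral and FGR hypotheses. In dimension 1 there are local convergence results without symmetry, such as [Ma].

The survey [CMa1, §1] records two open questions: scattering in the presence of translations in dimensions 1 and 2, and genericity of the additional hypotheses. Theorem 1.2 and Proposition 1.3 answer both in dimension 2. Genericity of the FGR was known for point nonlinearities [KKS] and for small Klein–Gordon solutions [BC], where the linear operator does not depend on the nonlinearity. Embedded eigenvalues have been excluded for pure powers [K], and their disappearance under perturbations of the potential is studied in [CPV].

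We borrow several tools:

- The refined profile of §2 is that of [CMa2].
- Inverting a Birman–Schwinger operator in spacetime, with a damping on the discrete modes, follows [Be, BeS].
- Comparison with an auxiliary operator that is regular at the threshold appears in [M, CT].
- The idea that orbital stability controls the FGR term comes from [CM].

Two ingredients are new. In the plane the free resolvent diverges logarithmically at the threshold, and the motion of the soliton perturbs it by a term of the same size. In §5 we show that this term has a strictly smaller constant. Next, $\beta$ cannot be varied without changing $\phi$, $H$ and the FGR coefficients at the same time. In §7–8 we continue analytically to nonlinearities that vanish near $0$, where the first variations are explicit.

We do not know whether (H1)–(H5) alone imply asymptotic stability. Theorem 1.1 leaves out countably many frequencies, and it does not decide whether a prescribed $\beta$ belongs to $\mathcal G$.

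We write $L^{2,s}=\langle x\rangle^{-s}L^2$, $\langle f,g\rangle=\int f\cdot\bar g$ and $(f,g)=\operatorname{Re}\langle f,g\rangle$. The Fourier transform in time is unitary, with $i\partial_t$ corresponding to $\tau$. We denote by $o(1)$ a quantity that tends to $0$ with the small parameter at hand ($\epsilon$ or $\delta$), uniformly in everything else.

## §2 Linearization, modulation and set up

The following facts are classical, see [W1, W2, GSS] and [CMa2, §1].

**Theorem 2.1.** *Assume (H1)–(H5). For small $\epsilon$ the solution is global and $\inf_{\theta,y}\|u(t)-e^{i\theta}\phi(\cdot-y)\|_{H^1}\le C\epsilon$. The spectrum of $H$ is real and symmetric, with essential part $\{|\tau|\ge\omega\}$. The generalized kernel is spanned by the vectors $(f,\bar f)$ with $f=i\phi,\ \partial_\omega\phi,\ \partial_k\phi,\ ix_k\phi$. Every eigenvalue $\lambda\neq0$ is semisimple, and its eigenfunctions satisfy $\lambda\langle\xi,\sigma_3\xi\rangle>0$.*

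Fix a sector $\ell$ and a number $\tau>\omega$. Then $(H-\tau)f=0$ is a real system of ODEs with constant Wronskian $r(f\cdot g'-f'\cdot g)$. Volterra equations give a basis $g_1,g_2$ of the solutions regular at $0$, and a solution $f_\tau\sim(0,K_\ell(\sqrt{\omega+\tau}\,r))$ which spans the solutions in $L^2$ at infinity. All three are analytic in $\tau$ and in the exponentially decaying potential.

Let $E_i(\tau)$ be the Wronskian of $f_\tau$ and $g_i$. Then $\tau$ is an eigenvalue exactly when $E=(E_1,E_2)=0$. A regular solution is bounded exactly when its Wronskian with $f_\tau$ vanishes. So under (H7) the bounded regular solutions are the multiples of
$$\psi=E_2g_1-E_1g_2=O(r^{-1/2}).\tag{2.1}$$

We now define the FGR coefficients, assuming (H6)–(H8). Let $\mathcal M$ be the set of minimal elements of $\{m\in\mathbb N_0^n:m\cdot\lambda>\omega\}$ for the componentwise order. For $m\in\mathcal M$ we have $|m|\ge2$ and $m\cdot\lambda<2\omega$.

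Let $z=(z_1,\dots,z_n)$, where $z_j=(z_{j,+},z_{j,-})\in\mathbb C^2$ if $\ell_j>0$ and $z_j\in\mathbb C$ if $\ell_j=0$. Set
$$w_{e_j}(z)=\xi_j(r)\sum_\pm z_{j,\pm}e^{\pm i\ell_j\vartheta},\qquad \mathcal N_\beta(\mathbf u)=\beta(\mathbf u_1\mathbf u_2)\,\sigma_3\mathbf u ,$$
where the sum has one term if $\ell_j=0$. Fix $m\in\mathcal M$. For $\mu\le m$ with $|\mu|\ge2$, let $G_\mu(z)$ be the part of degree $\mu_j$ in each $z_j$ of the formal Taylor series of $\mathcal N_\beta\big((\phi,\phi)+\sum_{0<\nu<\mu}w_\nu\big)$. For $\mu<m$ put $w_\mu=(H-\mu\cdot\lambda)^{-1}G_\mu$.

Call $z$ *pure* if each $z_j$ is a coordinate unit vector. In that case each $w_\mu$ and $G_\mu$ lies in a single sector and has a real radial profile. The FGR coefficients are
$$\Gamma_m(z)=\int_0^\infty G_m(z)\cdot\sigma_3\psi\;r\,dr,\qquad m\in\mathcal M,\ z\text{ pure},\tag{2.2}$$
where $\psi$ is (2.1) in the sector of $G_m(z)$, at $\tau=m\cdot\lambda$.

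**Lemma 2.2.** *Assume (H9). If $z_j\ne0$ whenever $m_j>0$, then $(H-m\cdot\lambda)f=G_m(z)$ has no solution in $L^2$.*

*Proof.* For each $j$ choose the nonzero coordinate of $z_j$ with the larger angular momentum. The product of the $m_j$-th powers of these coordinates is the only nonvanishing monomial of $G_m(z)$ in the highest sector. So in that sector $G_m(z)$ is a nonzero multiple of $G_m(z')$ with $z'$ pure. Pairing an $L^2$ solution with $\sigma_3\psi$ would give $\Gamma_m(z')=0$. ∎

In the rest of this section and in §4 we assume (H1)–(H9) at $\omega=\omega_0$. Put
$$\mathcal Z=\sum_{m\in\mathcal M}\prod_j|z_j|^{m_j},\qquad g(u)=\beta(|u|^2)u,\qquad X(u)=i\Delta u+ig(u).$$
A monomial of degree $\mu_j$ in $z_j$ and $\nu_j$ in $\bar z_j$ has *order* $\mu+\nu$ and *frequency* $(\mu-\nu)\cdot\lambda$. Estimates for $\Phi$, $\mathcal R$ and $e$ below hold with any number of derivatives and an exponential weight.

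**Lemma 2.3.** *There are polynomials $\Phi,\tilde\theta,\tilde y,\tilde v,\tilde\omega,\tilde z$ in $(z,\bar z)$, smooth in $\omega$ near $\omega_0$, such that*
$$X(\Phi)=i\tilde\theta\Phi-\tilde y\cdot\nabla\Phi+i\tilde v\cdot x\,\Phi+\tilde\omega\,\partial_\omega\Phi+D_z\Phi\,\tilde z+\mathcal R$$
*and the following hold.*

1. *$\Phi(\omega,0)=\phi_\omega$, and the part of $(\Phi,\bar\Phi)$ that is complex linear in $z$ is $\sum w_{e_j}(z)$.*
2. *$\tilde\theta-\omega,\ \tilde y,\ \tilde v,\ \tilde\omega$ are $O(|z|^2)$, and $\tilde z_j=-i\lambda_j(\omega)z_j+O(|z|^2|z_j|)$.*
3. *$\mathcal R=\mathcal R_0(z)+O((|z|+|\omega-\omega_0|)\mathcal Z)$, where $\mathcal R_0$ is a sum of monomials with order in $\mathcal M$. For $m\in\mathcal M$, the part of $i(\mathcal R_0,\bar{\mathcal R}_0)$ with frequency $m\cdot\lambda$ is $-G_m(z)$.*

*Proof.* We cancel the monomials with $(\mu+\nu)\cdot\lambda<\omega_0$ by induction on the degree. In vector form, the equation for a coefficient of $(\Phi,\bar\Phi)$ is $(H-(\mu-\nu)\cdot\lambda)f=F$. Here $F$ consists of known terms and of the unknown coefficients of $\tilde\theta,\dots,\tilde z$ multiplying discrete modes.

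By (H8) the operator is invertible unless $\mu-\nu\in\{0,\pm e_j\}$. If $\mu=\nu$, we choose the coefficients of $\tilde\theta,\tilde y,\tilde v,\tilde\omega$ so that $F$ has no component in the generalized kernel. If $\mu-\nu=\pm e_j$, we use $\tilde z_j$ to remove the component in the eigenspace. We then invert on the spectral complement. These choices commute with conjugation. They preserve exponential decay because the frequencies lie in the spectral gap.

Every monomial of $\tilde z_j$ contains a coordinate of $z_j$. This gives (2), and it shows that $D_z\Phi\,\tilde z$ does not lower the order. The remaining monomials have order at least some $m\in\mathcal M$. Those with order outside $\mathcal M$, and a Taylor remainder of high degree, are $O(|z|\mathcal Z)$.

By (H8) and minimality, a monomial with order in $\mathcal M$ and frequency $m\cdot\lambda$ has $\mu=m$ and $\nu=0$. All nonlinear terms of $\tilde\theta,\dots,\tilde z$ contain a factor $\bar z$. So the monomials with $\nu=0$ obey the recursion that defines $G_m$. ∎

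For $p=(\theta,y,v,\omega,z)$ let $\Psi(p)=e^{i\theta+iv\cdot(x-y)}\Phi(\omega,z)(x-y)$. By Galilean covariance,
$$X(\Psi)=D_p\Psi\,\tilde p+\mathcal R_p .\tag{2.3}$$
Here $\mathcal R_p$ is the same transform of $\mathcal R$. The $\theta$ component of $\tilde p$ is $\omega+|v|^2+O(|z|^2)$, and its $z$ component is $\tilde z$.

At $z=0$ the form $(i\cdot,\cdot)$ is nondegenerate on the tangent space to $\Psi$. Theorem 2.1 and the implicit function theorem therefore give a $C^1$ curve $p(t)$ with
$$u=\Psi(p)+\eta,\qquad (i\partial_{p_k}\Psi,\eta)=0\ \ \forall k,\qquad |\omega-\omega_0|+|v|+|z|+\|\eta\|_{H^1}\lesssim\epsilon .\tag{2.4}$$
Then
$$\dot\eta=X'(\Psi)\eta+iN+e,\qquad e=X(\Psi)-\partial_t\Psi=\mathcal R_p-D_p\Psi(\dot p-\tilde p),\tag{2.5}$$
where $N=g(\Psi+\eta)-g(\Psi)-g'(\Psi)\eta$. By (H1)–(H2), for some $c>0$ and some integer $d\ge3$,
$$|N|+|\nabla N|\lesssim\big(e^{-c|x-y|}|\eta|+|\eta|^2+|\eta|^d\big)(|\eta|+|\nabla\eta|).\tag{2.6}$$
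Put $\rho=\mathcal Z+\|\langle x-y\rangle^{-4}(|\eta|+|\nabla\eta|)\|_{L^2}$. The pairing of $N$ with a function exponentially localized at $y$ is $O(\rho^2)$.

Differentiate the orthogonality conditions in $t$, and (2.3) in $p_k$. Since $iX'(\Psi)$ is symmetric, we get
$$(i\partial_{p_k}\Psi,e)=-(\partial_{p_k}\Psi,N)+(i\partial_{p_k}\mathcal R_p,\eta)-(iD_p\partial_{p_k}\Psi\,(\dot p-\tilde p),\eta).$$
As $\partial_{p_k}\mathcal R_p=O(|z|)$, it follows that
$$|\dot p-\tilde p|\lesssim\rho,\qquad e=O(\rho),\qquad (i\partial_{p_k}\Psi,e)=O(\epsilon\rho).\tag{2.7}$$

## §3 Spacetime estimates for $H$

Here we assume (H1)–(H7). The two lemmas are proved in §5–6. Let $P_d$ be the spectral projection onto all the generalized eigenspaces of $H$, and let $P_c=1-P_d$. Set
$$\tilde H=HP_c-iP_d=H_0+\tilde V .$$
The operator $\tilde V$ maps $L^{2,-4}$ into $L^{2,4}$. For $t\in[0,\infty)$ let
$$Y=L^2_tL^{2,4}_x,\qquad Y'=L^2_tL^{2,-4}_x,\qquad \mathcal S=L^\infty_tL^2_x\cap L^3_tL^6_x\cap Y'.$$

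**Lemma 3.1.** *The resolvent $R(\tau)=(\tilde H-\tau)^{-1}$ extends from $\operatorname{Im}\tau>0$ to a bounded continuous function on $\operatorname{Im}\tau\ge0$ with values in $B(L^{2,4},L^{2,-4})$.*

**Lemma 3.2.** *Let $v(t)\in\mathbb R^2$ and $\gamma(t)\in\mathbb R$ satisfy $\|\dot v\|_{L^1}+\|\gamma\|_{L^\infty}\le\delta$, with $\delta$ small. Suppose that*
$$i\partial_tW=\tilde HW+\sigma_3(\gamma+\dot v\cdot x)W+F_1+F_2 .$$
*Then*
$$\|W\|_{\mathcal S}\lesssim\|W(0)\|_{L^2}+\|F_1\|_Y+\|F_2\|_{L^1L^2},\tag{3.1}$$
$$\|W+R(i\partial_t)F_1\|_{Y'}\lesssim\|W(0)\|_{L^2}+o(1)\|F_1\|_Y+\|F_2\|_{L^1L^2}.\tag{3.2}$$
*If $\mathbf U(t,s)$ is the propagator of $H_0+\sigma_3(\gamma+\dot v\cdot x)$, then $\mathbf U(0,t)W(t)$ converges in $L^2$ as $t\to\infty$.*

We also use a standard fact [Ag]. If $a>0$ and $G\in L^{2,4}$, then
$$\operatorname{Im}\langle(-\Delta-a-i0)^{-1}G,G\rangle\ge0,\ \text{ with equality only if }(-\Delta-a-i0)^{-1}G\in L^2.\tag{3.3}$$

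## §4 Proof of Theorem 1.2

Let
$$\mathcal X(T)=\epsilon+\|\eta\|_{L^\infty([0,T],H^1)\cap L^3([0,T],W^{1,6})}+\|\rho\|_{L^2[0,T]} .$$
By the local theory this function is finite and continuous. We show that $\mathcal X(T)\le\sqrt\epsilon$ implies $\mathcal X(T)\le C\epsilon$, with $C$ independent of $T$. The bound then holds for $T=\infty$.

### §4.1 A frame with velocity of bounded variation

Let $\mathcal A$ be one of $1$, $-i\partial_k$, $x_k-a$, with $a$ constant, and let $A(u)=(\mathcal Au,u)$. Write $Q(u)$ and $P_k(u)$ for the first two functionals. Then $B(u)=2(\mathcal Au,X(u))$ equals $0$, $0$, $2P_k(u)$ respectively.

The vector $i\mathcal A\Psi$ is tangent to the family $\Psi$. Hence $(\mathcal A\Psi,\eta)=0$ and $B'(\Psi)\eta=0$. Differentiating the first identity in $t$ and using the second, we get
$$(\mathcal A\Psi,e)=(\mathcal Ae,\eta)-(\mathcal A\Psi,iN).$$
At a given time choose $a=y_k$. Then the right side is $O(\rho^2)$, and so
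$$\tfrac d{dt}A(\Psi)=B(\Psi)-2(\mathcal A\Psi,e)=B(\Psi)+O(\rho^2).$$
Thus $v_*=P(\Psi)/Q(\Psi)=v+O(|z|)$ and $c_*=\int x|\Psi|^2dx/Q(\Psi)=y+O(|z|)$ satisfy
$$|\tfrac d{dt}Q(\Psi)|+|\dot v_*|+|\dot c_*-2v_*|\lesssim\rho^2 .\tag{4.1}$$
Put $y_*=y(0)+2\int_0^tv_*$. On $[0,T]$ we have $\|\dot v_*\|_{L^1}+|y_*-y|\lesssim\epsilon$.

Define $w$ by $\eta=e^{i\theta+iv_*\cdot(x-y_*)}w(t,x-y_*)$, and let $W=(w,\bar w)$. In this frame $\Psi$ becomes $\phi_{\omega_0}+O(\epsilon)$. By (2.4), $P_dW=O(\epsilon\rho)$. By (2.7) and Lemma 2.3, the vector $i(e,\bar e)$ becomes $S+O(\epsilon\rho)$, where
$$S=iP_c(\mathcal R_0,\bar{\mathcal R}_0).$$
So (2.5) takes the form
$$i\partial_tW=\tilde HW+\sigma_3(\gamma+\dot v_*\cdot x)W+S+\mathcal E,\qquad\gamma=\dot\theta-|v_*|^2-\omega_0=O(\epsilon).\tag{4.2}$$
The error $\mathcal E$ consists of $N$ and of terms that are $O(\epsilon\rho)$ in $L^{2,4}$ together with their gradients.

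The first term in (2.6) is bounded in $Y$ by $\|\eta\|_{L^6L^3}\|\eta\|_{L^3W^{1,6}}$. The other two are bounded in $L^1L^2$ by $\|\eta\|^3_{L^3W^{1,6}}$, since $\|\eta\|_{H^1}\lesssim\epsilon$. Therefore
$$\|\mathcal E\|_{Y+L^1L^2}+\|\nabla\mathcal E\|_{Y+L^1L^2}\lesssim\sqrt\epsilon\,\mathcal X .\tag{4.3}$$

### §4.2 Nonlinear estimates

For $t>T$ set $S,\mathcal E,\gamma,\dot v_*$ equal to zero, and continue $W$ by (4.2). We apply (3.1) to $W$ and then to $\partial_kW$. The equation for $\partial_kW$ has the additional sources $[\partial_k,\tilde V]W\in Y$ and $\sigma_3\dot v_{*k}W\in L^1L^2$, which the bound on $W$ controls. We obtain
$$\mathcal X\lesssim\epsilon+\|\mathcal Z\|_{L^2[0,T]}+\sqrt\epsilon\,\mathcal X .\tag{4.4}$$

It remains to bound $\mathcal Z$. We have $\|W(t)\|_{L^2}\lesssim\epsilon$ for all $t$: by (2.4) up to time $T$, and by (3.1) afterwards. The identity $\frac12\frac d{dt}\|W\|_{L^2}^2=\operatorname{Im}\langle\tilde VW+S+\mathcal E,W\rangle$ gives
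$$\int_0^\infty\operatorname{Im}\langle\tilde VW+S,W\rangle\,dt\lesssim\epsilon^2+\sqrt\epsilon\,\mathcal X^2 .$$
For real $\tau$ define
$$\mathfrak q_\tau(F)=\operatorname{Im}\langle\tilde Vf+F,f\rangle,\qquad f=-R(\tau)F .$$
These forms are bounded on $L^{2,4}$, uniformly and continuously in $\tau$. By (3.2) and Plancherel's theorem,
$$\int\mathfrak q_\tau(\hat S(\tau))\,d\tau\lesssim\epsilon\mathcal X+o(1)\mathcal X^2 .\tag{4.5}$$

Let $G=\tilde Vf+F$. For $\tau\ne\pm\omega_0$ we have $f=-(H_0-\tau-i0)^{-1}G$. Hence
$$\mathfrak q_\tau(F)=\operatorname{Im}\langle(H_0-\tau-i0)^{-1}G,G\rangle\ge0 .$$
Suppose that $\mathfrak q_{m\cdot\lambda}(P_cG_m(z))=0$. By (3.3), $f$ is an $L^2$ solution of $(H-m\cdot\lambda)f=-P_cG_m(z)$. Since $H-m\cdot\lambda$ is invertible on the range of $P_d$, Lemma 2.2 forces $\prod|z_j|^{m_j}=0$. By homogeneity in each $z_j$ and compactness,
$$\mathfrak q_{m\cdot\lambda}(P_cG_m(z))\gtrsim\prod_j|z_j|^{2m_j}.\tag{4.6}$$

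Split $S=\sum S_\Omega$ according to the frequency $\Omega$ of the monomials. These have degree at least 2. So Lemma 2.3(2) and (2.7) give $(i\partial_t-\Omega)S_\Omega=O(\epsilon\rho)$ on $(0,T)$. The jumps of $S_\Omega$ at $0$ and $T$ are $O(\epsilon^2)$. Therefore the $L^2_\tau L^{2,4}_x$ norm of $\hat S_\Omega$ on $|\tau-\Omega|>\sqrt\epsilon$ is $O(\sqrt\epsilon\,\mathcal X)$.

As $\mathfrak q_\tau\ge0$, we may restrict the integral in (4.5) to the disjoint intervals $|\tau-m\cdot\lambda|\le\sqrt\epsilon$, $m\in\mathcal M$. On each of them we replace $\mathfrak q_\tau$ by $\mathfrak q_{m\cdot\lambda}$ and $S$ by $S_{m\cdot\lambda}=-P_cG_m(z)$. The total error is $o(1)\mathcal X^2$. Plancherel's theorem and (4.6) yield
$$\|\mathcal Z\|^2_{L^2[0,T]}\lesssim\epsilon\mathcal X+o(1)\mathcal X^2 .$$
Together with (4.4), this proves $\mathcal X\lesssim\epsilon$.

Now let $T=\infty$. The function $\mathcal Z$ is in $L^2$, it dominates a power of each $|z_j|$, and $\dot z$ is bounded. Hence $z\to0$. By (4.1), $v_*$ and $Q(\Psi)$ converge. So $v\to v_+$, and $\omega\to\omega_+$ by (H5). Also $y/t\to2v_+$, because $y-y_*$ is bounded.

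Finally, $\mathbf U$ is the free flow written in the moving frame, and $\nabla\eta$ corresponds to $(\nabla+iv_*)w$. The last assertion of Lemma 3.2, applied to $W$ and $\partial_kW$, shows that $e^{-it\Delta}\eta(t)$ converges in $H^1$. The bounds on $\omega_+$, $v_+$ and $h_+$ follow from (2.4). ∎

## §5 A scalar estimate along the trajectory

Let $\int_0^\infty|\dot v|\le\delta$. For $s<t$ let $\bar v$ be the mean of $v$ on $[s,t]$, and put
$$\operatorname{var}(s,t)=\int_s^t|\dot v|,\qquad\Theta(t,s)=-\int_s^t|v-\bar v|^2 .$$
Then $\partial_t\Theta=-|v(t)-\bar v|^2$ and $\partial_s\Theta=|v(s)-\bar v|^2$. Hence
$$|\Theta|\le\operatorname{var}^2\,(t-s),\qquad|\nabla\Theta|\le2\operatorname{var}^2 .\tag{5.1}$$
Let $k$ and $k_0$ be the integral operators with kernels $e^{i\Theta}/(1+t-s)$ and $1/(1+t-s)$ on $s<t$. The symbol of $k_0$ is $\Lambda(\tau)+O(1)$, where $\Lambda=\max(0,\ln|\tau|^{-1})$.

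Define $t_0=0$ and $I_j=[t_j,t_{j+1})$ recursively by
$$\kappa_j:=\int_{I_j}(|\dot v|+\delta e^{-t})\,dt=|I_j|^{-1/1.9}.$$
Then $\sum\kappa_j\le2\delta$ and $t_j\to\infty$. We work on $[0,t_J]$, with constants independent of $J$. In this section $\|\cdot\|$ is the $L^2_t$ norm, $f_j=1_{I_j}f$, and
$$[f]^2=\int\Lambda|\hat f|^2d\tau,\qquad\|f\|_*^2=\|f\|^2+\sum_j[f_j]^2 .$$

**Lemma 5.1.** *For small $\delta$ the following hold.*

*(a) The kernel $\operatorname{var}(s,t)/(1+t-s)$ has norm $o(1)$ on $L^2$. So does $k-k_0$ on each $L^2(I_j)$.*

*(b) $|\langle kf,g\rangle|\lesssim\|f\|_*\|g\|_*$, and $\operatorname{Re}\langle kf,f\rangle\ge\frac1{17}\|f\|_*^2-C\|f\|^2$.*

*(c) For $g\in L^2(\mathbb R)$, $|\langle(k-k_0)f,g\rangle|\le o(1)\|f\|_*\|(1+\Lambda)\hat g\|$.*

*Proof.* Let $c_j=\kappa_0+\dots+\kappa_{j-1}+\kappa_j/2$. For a large fixed $M$ let
$$\mathcal P_l=\{(i,j):i<j,\ M^{-l-1}<2(c_j-c_i)\le M^{-l}\}.$$
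Only indices $l\ge l_0$ occur, where $l_0\to\infty$ as $\delta\to0$. If $(i,j)\in\mathcal P_l$, then $\kappa_i+\dots+\kappa_j\le M^{-l}$. Hence $\operatorname{var}\le M^{-l}$ on $I_i\times I_j$, and each of $I_i,\dots,I_j$ has length at least $M^{1.9l}$.

*Step 1.* We claim that, if $M$ is large,
$$\sum_{(i,j)\in\mathcal P_l}\int_{I_j}\int_{I_i}\frac{|f(s)||g(t)|}{t-s}\,ds\,dt\le1.6\,\ln M\,\|f\|\|g\| .\tag{5.2}$$
Put $d=M^{-l-1}/2$ and $\chi(a)=(|a|+d/200)^{-1/2}1_{|a|\le Md}$. If $(i,j)\in\mathcal P_l$ and $c_i<a<c_j$, then $c_j-c_i\ge(c_j-c_i+d/100)/1.01$. The inequality between the arithmetic and geometric means gives
$$(c_j-c_i)^{-1}\le\tfrac{1.01}2\chi(a-c_i)\chi(c_j-a).$$
Insert $1=(c_j-c_i)^{-1}\int_{c_i}^{c_j}da$ in (5.2). For fixed $a$, a single time separates the intervals with $c_i<a$ from those with $c_j>a$. Hilbert's inequality, which has constant $\pi$, bounds the left side of (5.2) by
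$$\frac{1.01\pi}2\int\Big(\sum_{c_i<a}\chi^2(a-c_i)\|f_i\|^2\Big)^{1/2}\Big(\sum_{c_j>a}\chi^2(c_j-a)\|g_j\|^2\Big)^{1/2}da .$$
By Cauchy–Schwarz this is at most $\frac{1.01\pi}2\ln(1+200M)\|f\|\|g\|$. Since $1.01\pi/2<1.6$, (5.2) follows. We now fix $M$.

For the first kernel in (a), the blocks $\mathcal P_l$ contribute $O(M^{-l})$. The diagonal blocks contribute at most $\kappa_j\ln(1+|I_j|)=o(1)$. On $I_j\times I_j$ we have $|k-k_0|\le\kappa_j^2$, and $\kappa_j^2|I_j|=\kappa_j^{0.1}$. This proves (a).

*Step 2.* Divide each $I_j$ with $\kappa_j\le M^{-l}$ into equal cells of length between $L=M^{1.8l}$ and $2L$. Let $E_l$ average over these cells, and vanish on the other intervals. Let $\Pi_l$ be the Fourier projection onto $|\tau|\le\nu=M^{-1.7l}$.

If $\Pi_lf=0$, then $f=F'$ with $\|F\|\le\nu^{-1}\|f\|$. On each cell, $\sup|F|^2\lesssim L^{-1}\int|F|^2+\int|Ff|$. Summing over the cells gives $\|E_lf\|^2\lesssim(\nu L)^{-1}\|f\|^2$. So, for every $f$,
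$$\|E_lf\|\le\|\Pi_lf\|+CM^{-0.05l}\|f\|.\tag{5.3}$$
Also $\sum_{l\ge1}\|\Pi_lf\|^2\le[f]^2/(1.7\ln M)$. Applying these bounds to each $f_j$, we find
$$1.6\ln M\sum_l\|E_lf\|^2\le\tfrac{16}{17}\sum_j[f_j]^2+C\|f\|^2 .\tag{5.4}$$

*Step 3.* We split $\langle kf,g\rangle$ into three parts. By (a), the diagonal blocks give $\sum_j\int\Lambda\hat f_j\overline{\hat g_j}+O(\|f\|\|g\|)$. The adjacent blocks, $j=i+1$, give at most $\pi\|f\|\|g\|$ by Hilbert's inequality.

For the other pairs in $\mathcal P_l$ we have $t-s\ge M^{1.9l}$. By (5.1), the kernel differs from its mean on a product of two cells by $O(M^{-0.1l}/(t-s))$. By (5.2), these pairs contribute at most
$$1.6\ln M\,\|E_lf\|\|E_lg\|+CM^{-0.1l}\|f\|\|g\| .$$
Summing over $l$ and using (5.4) proves (b).

*Step 4.* The kernel $D$ of $k-k_0$ satisfies $|D|\le\min(\operatorname{var}^2,2/(t-s))$ and $|\nabla D|\lesssim\operatorname{var}^2/(t-s)$. So for every pair in $\mathcal P_l$, adjacent or not, $D$ differs from its cell means by $O(M^{-0.2l}/(t-s))$. For cells at distance less than $L$, this follows from $|D|\le M^{-2l}$. As in Step 3,
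$$|\langle(k-k_0)f,g\rangle|\lesssim\|f\|_*\Big(\sum_{l\ge l_0}\|E_lg\|^2\Big)^{1/2}+o(1)\|f\|\|g\| .$$
Now use (5.3) and $\|\Pi_lg\|\lesssim l^{-1}\|\Lambda\hat g\|$ to obtain (c). ∎

## §6 Proofs of Lemmas 3.1 and 3.2

Let $U(t,s)$ be the propagator of $-\Delta+\dot v\cdot x$. It is the free flow in a frame moving with velocity $2v$, so it satisfies the Strichartz estimates. Explicitly,
$$U(t,s)=e^{i\Theta}\,e^{i(\bar v-v(t))\cdot x}\,e^{i(t-s)\Delta}\,e^{-i(\bar v-v(s))\cdot x}.$$
Write
$$e^{it\Delta}=\frac{\mathbf 1\otimes\mathbf 1}{4\pi i(1+t)}+b(t),\qquad (\mathbf 1\otimes\mathbf 1)F=\int F\,dx .$$
The explicit kernel shows that $b(t):L^{2,4}\to L^{2,-4}$ is compact, with norm $O((1+t)^{-2})$.

In the same operator norm, removing the two plane waves from $U$ costs $O(\operatorname{var}/(1+t-s))$. The term $(e^{i\Theta}-1)b(t-s)$ has the same size. By Lemma 5.1(a), the operator $\mathcal DF=\int_0^tU(t,s)F(s)\,ds$ therefore satisfies
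$$\mathcal D=\frac k{4\pi i}\,\mathbf 1\otimes\mathbf 1+B_v,\qquad\|B_v-B_0\|_{Y\to Y'}=o(1),\tag{6.1}$$
where $B_0$ is convolution with $b$.

Fix a real radial $q\in C_0^\infty$ with $\int q=1$, and let $\Pi w=\langle w,q\rangle q$. Consider the damped equation
$$w_t=i\Delta w-i\dot v\cdot x\,w-\Pi w+F .\tag{6.2}$$
Let $\mathcal K_vF$ be its solution with $w(0)=0$.

**Lemma 6.1.** *(a) Solutions of (6.2) satisfy $\|w\|_{\mathcal S}\lesssim\|w(0)\|_{L^2}+\|F\|_{Y+L^1L^2}$, and $U(0,t)w(t)$ converges in $L^2$.*

*(b) $\|\mathcal K_v-\mathcal K_0\|_{Y\to Y'}=o(1)$.*

*(c) The symbol $\mathcal K(\tau):L^{2,4}\to L^{2,-4}$ of $\mathcal K_0$ is compact, continuous on $\operatorname{Im}\tau\ge0$, holomorphic in the interior, and tends to $0$ at infinity. The function $\mathcal K(0)F$ is the unique bounded solution of $-i\Delta w+\Pi w=F$.*

*Proof.* By Minkowski's inequality and dominated convergence, sources in $L^1L^2$ reduce to the homogeneous problem. So let $F\in Y$. Write $F=F^0+m_Fq$ with $m_F=\int F\,dx$, and put $f=m_F-\langle w,q\rangle$. Then
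$$w=U(\cdot,0)w(0)+\mathcal D(F^0+fq),\qquad a_vf=m_F-\langle U(\cdot,0)w(0)+B_vF^0,q\rangle,\tag{6.3}$$
where $a_vf=f+\langle\mathcal D(fq),q\rangle$.

For any interval $I$,
$$\Big\|\int_IU(0,s)G(s)\,ds\Big\|_{L^2}^2=2\operatorname{Re}\langle\mathcal D1_IG,1_IG\rangle_{t,x}.\tag{6.4}$$
Take $G=F^0+fq$, and estimate its two terms separately with (6.1). For $F^0$ the term with $k$ vanishes. For $fq$, split $I$ into a union of whole intervals $I_j$ and at most two pieces, each contained in one $I_j$. On the union use Lemma 5.1(b). On the pieces use Lemma 5.1(a) and the boundedness of the imaginary part of the symbol of $k_0$. This bounds (6.4) by $C\varpi(I)$, where
$$d\varpi=\Big(\|F^0\|_{L^{2,4}}^2+|f|^2+\sum_j[f_j]^2|I_j|^{-1}1_{I_j}\Big)dt .$$
This holds for arbitrary $f$ and arbitrary $F^0$ of mean zero. By duality,
$$|\langle U(\cdot,0)w(0),F^0+fq\rangle_{t,x}|\lesssim\|w(0)\|_{L^2}(\|F^0\|_Y+\|f\|_*).\tag{6.5}$$

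By (6.4), $\operatorname{Re}\langle a_vf,f\rangle\ge\|f\|^2$. By (6.1) and Lemma 5.1(b), $-\operatorname{Im}\langle a_vf,f\rangle\ge\frac1{68\pi}\|f\|_*^2-C\|f\|^2$. Hence
$$\|f\|_*^2\lesssim|\langle a_vf,f\rangle| .\tag{6.6}$$
From (6.3), (6.5) and (6.6) we get $\|f\|_*\lesssim\|w(0)\|_{L^2}+\|F\|_Y$, uniformly in $J$. So $\varpi$ is a finite measure on $[0,\infty)$. This gives the $L^\infty L^2$ bound and the convergence of $U(0,t)w(t)$.

For the $L^3L^6$ bound we use the argument of [CK]. Normalize $\varpi$ to mass 1, and divide time dyadically according to $\varpi$. Then $\int_0^tU(0,s)G\,ds$ is a sum over $n$ of step functions of $t$. The $n$-th of them has at most $2^n$ steps, with values of $L^2$ norm $O(2^{-n/2})$. Strichartz's estimate gives the bound $\sum_n(2^n2^{-3n/2})^{1/3}<\infty$.

For any $G\in Y$,
$$\langle w,G\rangle_{t,x}=\langle U(\cdot,0)w(0)+B_v(F^0+fq),G^0\rangle_{t,x}+\langle m_F-f,m_G\rangle_t .\tag{6.7}$$
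With (6.5), this gives the $Y'$ bound and completes (a).

The symbol $a(\tau)$ of $a_0$ has real part at least 1 and tends to 1 at infinity. It tends to $\infty$ at $0$, and $|a(\tau)|\approx1+\Lambda(\tau)$ for real $\tau$. Given $h,h'\in L^2$, put $f=a_v^{-1}h$ and $g=(a_0^{-1})^*h'$. Then $\|f\|_*\lesssim\|h\|$ and $\|(1+\Lambda)\hat g\|\lesssim\|h'\|$. Moreover
$$\langle(a_v^{-1}-a_0^{-1})h,h'\rangle=\langle(a_0-a_v)f,g\rangle .$$
By (6.1) and Lemma 5.1(c), $\|a_v^{-1}-a_0^{-1}\|=o(1)$. Now (b) follows from (6.3) and (6.7).

The same two formulas give the first part of (c). Indeed $b$ is integrable, and $1/a$ is continuous on the closed half plane, with $1/a(0)=0$. At $\tau=0$ the solution is a constant plus a multiple of the logarithmic potential of $F^0$. It is bounded because $\int F^0=0$. Finally, a bounded solution of $i\Delta w=\Pi w$ has $\langle w,q\rangle=0$. It is therefore constant, and hence zero. ∎

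*Proof of Lemma 3.1.* Let $\mathbf K(\tau)=(i(H_0-\tau)+\Pi)^{-1}$. Its diagonal entries are $\mathcal K(\tau-\omega)$ and the complex conjugate of $\mathcal K(-\bar\tau-\omega)$. With $V=V[\beta]$, set
$$A_V(\tau)=1-\mathbf K(\tau)(\Pi-iV).\tag{6.8}$$
This is a compact perturbation of the identity on $L^{2,-4}$. It is continuous in $(\tau,V)$ and tends to $1$ as $\tau\to\infty$.

By Lemma 6.1(c), the kernel of $A_V(\pm\omega)$ consists of the bounded solutions of $Hf=\pm\omega f$. At other points the kernel consists of the solutions of $f=-(H_0-\tau-i0)^{-1}Vf$. These are exactly the eigenfunctions of $H$: for real $|\tau|>\omega$, use (3.3) and the fact that $\langle\sigma_3Vf,f\rangle$ is real.

Thus under (H6) the eigenvalues do not accumulate at $\pm\omega$, and there are finitely many in $(-\omega,\omega)$.

Now let $A_{\tilde V}(\tau)f=0$. Then $(\tilde H-\tau)f=0$, so $(i+\tau)P_df=0$ and $P_df=0$. Hence $f\in\ker A_V(\tau)$. By (H6)–(H7) this kernel lies in the range of $P_d$, so $f=0$. Therefore $A_{\tilde V}(\tau)^{-1}$ is bounded and continuous on $\operatorname{Im}\tau\ge0$, and $R(\tau)=iA_{\tilde V}(\tau)^{-1}\mathbf K(\tau)$. ∎

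*Proof of Lemma 3.2.* Let $\mathbf K_{v,\gamma}$ be the solution operator, with zero data, of
$$W_t=-i\big(H_0+\sigma_3(\gamma+\dot v\cdot x)\big)W-\Pi W+F .$$
Its entries are $e^{-i\int(\omega+\gamma)}\mathcal K_v\,e^{i\int(\omega+\gamma)}$ and the complex conjugate of this operator.

By Lemma 6.1(c), $\mathcal K_0$ is a norm limit of convolutions with bounded, compactly supported kernels. So its commutator with $e^{i\int\gamma}$ has norm $o(1)$. With Lemma 6.1(b), this gives $\|\mathbf K_{v,\gamma}-\mathbf K(i\partial_t)\|_{Y\to Y'}=o(1)$.

The equation for $W$ reads
$$\big(1-\mathbf K_{v,\gamma}(\Pi-i\tilde V)\big)W=W^0-i\mathbf K_{v,\gamma}F_1 .$$
Here $W^0$ is the damped solution generated by $W(0)$ and $F_2$. The operator on the left is $A_{\tilde V}(i\partial_t)+o(1)$. The symbol $A_{\tilde V}^{-1}$ is bounded and holomorphic in the upper half plane. So a Neumann series gives a bounded causal inverse on $Y'$. This proves (3.2) and the $Y'$ part of (3.1). Lemma 6.1(a), with the source $(\Pi-i\tilde V)W-iF_1-iF_2$, gives the rest. ∎

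## §7 Variations of the nonlinearity in the tail

Scaling replaces $(\beta,\omega)$ by $(\beta/\omega,1)$, so we take $\omega=1$. Call $\beta$ *flat* if it vanishes on some interval $[0,s_0]$. In this section $\beta$ is flat, and $r_0>0$ is defined by $\phi(r_0)^2=s_0$. We call $\{r\le r_0\}$ the *core*.

Outside the core all our equations are free. In particular $\phi$ is a multiple of $K_0(r)$ there. An eigenfunction with $0<\lambda<1$ in the sector $\ell\geq0$ equals
$$\xi=\big(A\,K_\ell(\sqrt{1-\lambda}\,r),\ B\,K_\ell(\sqrt{1+\lambda}\,r)\big),\qquad(A,B)\ne(0,0).$$
For a bounded solution with $\lambda=1$, the first entry is $Ar^{-\ell}$ instead.

We vary $\beta$ along $\beta+tb$ with $b\in C_0^\infty(0,s_0)$. In §7–8 a dot denotes $\partial_t$ at $t=0$. Put
$$\mathcal L_0(b)=\int b(\phi^2)\phi^2\,r\,dr,\qquad\mathcal L_\xi(b)=\int V[b]\xi\cdot\sigma_3\xi\;r\,dr .$$
The Green's function of the free equation gives the following fact.

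$(*)$ *Let $F(r)e^{i\ell\vartheta}$ be supported outside the core, and let $\int F\,K_\ell(ar)\,r\,dr=0$ with $a>0$. Then $(-\Delta+a^2)^{-1}(Fe^{i\ell\vartheta})$ vanishes in the core.*

For example, $L_+\dot\phi=b(\phi^2)\phi$. So if $\mathcal L_0(b)=0$, then $\dot\phi$ vanishes in the core and $\dot V=V[b]$.

All the functionals we shall meet are finite sums
$$\mathcal L(b)=\sum_\iota\int\big(P_\iota(s\partial_s)b\big)(\phi^2)\,h_\iota(r)\,dr .\tag{7.1}$$
The $P_\iota$ are polynomials. The $h_\iota$ are holomorphic in a right half plane, and there $h_\iota=r^{a_\iota}e^{\alpha_\iota r}(c_\iota+O(1/r))$ with $c_\iota\ne0$.

**Lemma 7.1.** *Suppose that $P_1(\alpha_1/2)\neq0$ and that one of the following holds:*

*(a) $\operatorname{Re}\alpha_\iota<\operatorname{Re}\alpha_1$ for all $\iota\ne1$;*

*(b) all $a_\iota=0$, and $\operatorname{Im}\alpha_\iota\ge\operatorname{Im}\alpha_1$ and $\alpha_\iota\ne\alpha_1$ for all $\iota\neq1$.*

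*Then $\mathcal L\not\equiv0$.*

*Proof.* The transpose of $s\partial_s=\frac\phi{2\phi'}\partial_r$ is $\mathsf Dh=-(\frac\phi{2\phi'}h)'$. In a right half plane, $\phi/\phi'=-1+O(1/r)$. If $\mathcal L\equiv0$, then
$$0=\sum_\iota P_\iota(\mathsf D)h_\iota=\sum_\iota r^{a_\iota}e^{\alpha_\iota r}\big(c_\iota P_\iota(\alpha_\iota/2)+O(1/r)\big)$$
for large real $r$, and hence in a half plane. In case (a), let $r\to+\infty$. In case (b), multiply by $e^{-\alpha_1r}$ and take the mean value along a vertical ray going upwards. In both cases $c_1P_1(\alpha_1/2)=0$, a contradiction. ∎

**Lemma 7.2.** *Let $\xi_j$ be finitely many real eigenfunctions with $0<\lambda_j<1$ and $\ell_j\geq0$. Suppose that the pairs $(\lambda_j,\ell_j)$ are distinct among those with $A_j\neq0$, and also among those with $A_j=0$. Then $\mathcal L_0$ and the $\mathcal L_{\xi_j}$ are linearly independent. If $\xi\ne0$ is a real bounded solution with $\lambda=1$ in one sector, then $\mathcal L_0$ and $\mathcal L_\xi$ are independent.*

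*Proof.* Up to sign, $\mathcal L_\xi$ has three terms:

- $h=r(\xi^{(1)})^2$, with $P(\sigma)=1+\sigma$ and $\alpha=-2\sqrt{1-\lambda}$;
- $h=r(\xi^{(2)})^2$, with $P(\sigma)=1+\sigma$ and $\alpha=-2\sqrt{1+\lambda}$;
- $h=r\xi^{(1)}\xi^{(2)}$, with $P(\sigma)=2\sigma$ and $\alpha=-\sqrt{1-\lambda}-\sqrt{1+\lambda}$.

For the first two, $P(\alpha/2)\ne0$. The functional $\mathcal L_0$ has $P=1$ and $\alpha=-2$.

In the asymptotic series of $xe^{2x}K_\ell(x)^2$, the coefficient of $x^{-n}$ is a polynomial in $\ell^2$ of degree exactly $n$. By Vandermonde's determinant, a nontrivial combination of the $K_\ell^2$ with distinct $\ell\ge0$ has the form $x^ae^{-2x}(c+O(1/x))$ with $c\ne0$. So we may merge the squares that have the same $\lambda$ and the same component into one term of (7.1).

Consider a nontrivial linear relation. If it involves some $\xi_j$ with $A_j\ne0$, take the largest such $\lambda_j$. The corresponding first term decays more slowly than all the others, which contradicts Lemma 7.1(a). Otherwise the slowest term is $\mathcal L_0$ if it is present, and the second term with the smallest $\lambda_j$ if it is not. Lemma 7.1(a) applies again. The case $\lambda=1$ is the same, with $\alpha=0$ when $A\ne0$. ∎

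## §8 Proof of Proposition 1.3

Let $\mathcal T_5=\mathcal T$. For $6\le i\le9$, let $\mathcal T_i$ be the set of triples satisfying (H1)–(H$i$). These sets are open, by the continuity of (6.8), of the eigenvalues, and of (2.2).

Fix $(\beta_*,1,\phi_*)\in\mathcal T_{i-1}$ and $s_1>\phi_*(0)^2$. For small $\delta$ let
$$\mathcal U=\Big\{\beta\in\mathcal B:\ \sup_{0<s\le s_1}s^{-1/2}\big(|\beta-\beta_*|+s|\beta'-\beta_*'|\big)<\delta\Big\}.$$
This set is open and convex. It contains flat nonlinearities, obtained by cutting off $\beta_*$ near $0$.

For $\beta\in\mathcal U$ and bounded $u$ with $u^2\le s_1$, the map $u\mapsto(\beta-\beta_*)(u^2)u$ has Lipschitz constant $O(\delta)$. A contraction argument in $e^{-c\langle x\rangle}H^2_{\rm rad}$, with $c>0$ small, gives a solution $\phi_\beta=\phi_*+O(\delta)$. Its potential satisfies $\sup e^{c|x|}|V_\beta-V_{\beta_*}|\lesssim\delta$.

The number $0$ remains the lowest eigenvalue of $-\Delta+1-\beta(\phi_\beta^2)$, and of $L_+$ in the sector $\ell=1$. Hence $\phi_\beta>0$ and $\phi_\beta'<0$. The other conditions defining $\mathcal T_{i-1}$ depend only on $\phi_\beta$ and $V_\beta$, so they also persist on $\mathcal U$.

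The operators $A_V(\tau)-1$ commute with rotations and form a precompact family of compact operators. So eigenvalues and threshold solutions occur only in a fixed finite set of sectors.

Call $\beta$ *polynomial* if it is a polynomial on $[0,s_1]$. Such $\beta$ are dense in $\mathcal B$. A *test function* is a smooth function $\Gamma$ of $\beta|_{[0,s_1]}$, defined on $\mathcal U$, that is real analytic on finite dimensional families of polynomial $\beta$.

If a test function vanishes on a nonempty open set, then it vanishes on all of $\mathcal U$. To see this, join a polynomial in the open set to any other polynomial in $\mathcal U$ by a segment, and then use density. In particular, a product of nonzero test functions is nonzero.

**Lemma 8.1.** *There is a test function $\Gamma\not\equiv0$ on $\mathcal U$ such that (H$i$) holds wherever $\Gamma\ne0$.*

*Proof.* By the analytic implicit function theorem, $\phi_\beta$, $V_\beta$ and the functions $\beta^{(k)}(\phi_\beta^2)$ depend analytically on polynomial $\beta$. They depend smoothly on $\beta$ in general. So the functions defined below are test functions. Note that $\beta+tb$ is flat whenever $\beta$ and $b$ are as in §7.

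*The case (H6).* Let $\Gamma$ be the determinant of the Lyapunov–Schmidt reduction of $A_{V_\beta}(1)$ to its kernel and cokernel at $\beta_*$. It vanishes exactly when (H6) fails.

Suppose that $\Gamma\equiv0$. Among the flat $\beta\in\mathcal U$, choose one for which the kernel has the least dimension. This dimension is then constant along $\beta+tb$ for small $t$. So a nonzero real threshold solution $\xi$ in some sector extends to a differentiable family. The derivative $\dot\xi$ is bounded and solves $(H-1)\dot\xi=-\dot V\xi$.

Pair this equation with $\sigma_3\xi$. There is no boundary term, because for large $r$ both first components are multiples of $r^{-\ell}$. So $\mathcal L_\xi=0$ on $\ker\mathcal L_0$. This contradicts Lemma 7.2.

*The case (H7).* By (6.8) and (H6), the eigenvalues in $(1,\infty)$ form a compact set. At each of them $\partial_\tau E\ne0$. Otherwise $\partial_\tau f_\tau$ would be a regular decaying solution of $(H-\tau)f=f_\tau$, and this would give $\langle f_\tau,\sigma_3f_\tau\rangle=0$, against Theorem 2.1.

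Hence there are finitely many such eigenvalues at $\beta_*$. For $\beta\in\mathcal U$, every embedded eigenvalue is close to one of them and lies in the same sector. Near each one, solve for $\tau(\beta)$ by setting to zero a component of $E$ whose $\tau$-derivative is nonzero. The other component, evaluated at $\tau(\beta)$, is a test function. Let $\Gamma$ be the product of these functions.

Suppose that one factor vanishes identically, and take a flat $\beta\in\mathcal U$. Its eigenfunction $\xi$ equals $(0,K_\ell(\sqrt{1+\tau}\,r))$ outside the core. Since $E=0$, all regular solutions are bounded. Choose a real one, $\psi$, independent of $\xi$. Outside the core, $\psi^{(1)}$ is a nonzero real combination of the two Hankel functions of $\varkappa r$, where $\varkappa=\sqrt{\tau-1}$. So both Hankel functions occur in it.

Pair the equation $(H-\tau)\dot\xi+\dot V\xi=\dot\tau\xi$ with $\sigma_3\xi$ and with $\sigma_3\psi$. It follows that $\int V[b]\xi\cdot\sigma_3\psi\,r\,dr$ vanishes on $\ker\mathcal L_0\cap\ker\mathcal L_\xi$. So it is a linear combination of $\mathcal L_0$ and $\mathcal L_\xi$. But it contains a term with $P(\sigma)=\sigma$ and $\alpha=-i\varkappa-\sqrt{1+\tau}$. Every other exponent in the relation has larger imaginary part. This contradicts Lemma 7.1(b).

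*The case (H8).* The number $n$ is constant on $\mathcal U$. For $D$ large put
$$\Gamma=\prod_{\mu\in\mathbb Z^n,\ 0<|\mu|\le D}(\mu\cdot\lambda)(\mu\cdot\lambda-1).$$
This is a symmetric polynomial in the $\lambda_j$, and therefore a test function.

Among the flat $\beta\in\mathcal U$, choose one with the largest number of distinct pairs $(\lambda_j,\ell_j)$. Then no eigenvalue splits along $\beta+tb$. For $b\in\ker\mathcal L_0$ and any real eigenfunction $\xi$ in one sector,
$$\dot\lambda=\mathcal L_\xi(b)\Big/\!\int\xi\cdot\sigma_3\xi\,r\,dr .$$
A multiple eigenvalue in one sector would have an eigenfunction with $A=0$ and another with $B=0$. Both would give the same $\dot\lambda$, against Lemma 7.2.

So the pairs are distinct. By Lemma 7.2 again, $b\mapsto(\dot\lambda_1,\dots,\dot\lambda_n)$ maps $\ker\mathcal L_0$ onto $\mathbb R^n$. Hence
$$\text{the vectors }\lambda\text{ of the flat }\beta\in\mathcal U\text{ contain an open subset of }\mathbb R^n .\tag{8.1}$$
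In particular $\Gamma\not\equiv0$.

*The case (H9).* The set $\mathcal M$ is constant on $\mathcal U$. Let $\Gamma$ be the product of the coefficients (2.2). Suppose that one of them, $\Gamma_m$, vanishes identically.

The functions $1$, $\sqrt{1\pm\mu\cdot\lambda}$ for $0<\mu<m$, and $\sqrt{1+m\cdot\lambda}$ are linearly independent analytic functions of $\lambda$. Indeed, on a generic ray they become functions $\sqrt{1+at}$ with distinct $a$. The argument for (8.1) applies on the present $\mathcal U$. So we can choose a flat $\beta\in\mathcal U$ for which these numbers are linearly independent over $\mathbb Q$.

Write $\mathbf u=(\phi,\phi)+\sum_{0<\mu<m}\zeta^\mu w_\mu$ with formal variables $\zeta$, and let $[\,\cdot\,]_\mu$ denote the coefficient of $\zeta^\mu$. The equations for $\phi$, the $\xi_j$ and the $w_\mu$ all have the form $(H_0-\mu\cdot\lambda)w_\mu=[\mathcal N_\beta(\mathbf u)]_\mu$, with $w_0=(\phi,\phi)$. Their derivatives are
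$$(H_0-\mu\cdot\lambda)\dot w_\mu-(\mu\cdot\dot\lambda)w_\mu=[\mathcal N_\beta'(\mathbf u)\dot{\mathbf u}]_\mu+[\mathcal N_b(\mathbf u)]_\mu,\qquad0\le\mu<m .\tag{8.2}$$
We impose finitely many linear conditions on $b$, with each Bessel function taken in the relevant sector:

1. For $0\le\mu<m$, the first component of $[\mathcal N_b(\mathbf u)]_\mu$ is orthogonal to $K_\ell(\sqrt{1-\mu\cdot\lambda}\,r)$, and the second is orthogonal to $K_\ell(\sqrt{1+\mu\cdot\lambda}\,r)$.
2. The second component of $V[b]\psi$ is orthogonal to $K_\ell(\sqrt{1+m\cdot\lambda}\,r)$.

By $(*)$ and condition 1, the functions $(H_0-\mu\cdot\lambda)^{-1}[\mathcal N_b(\mathbf u)]_\mu$ vanish in the core. Since $\mathcal N'_\beta(\mathbf u)$ is supported in the core, they solve (8.2) with $\mu\cdot\dot\lambda=0$. By uniqueness they are the true derivatives, up to the normalization of the $\xi_j$.

Similarly, by condition 2, the solution of $(H-m\cdot\lambda)\dot\psi=-V[b]\psi$ that vanishes in the core is bounded. So it is the true derivative of $\psi$, up to a multiple of $\psi$. Normalizations do not matter, because $\Gamma_m=0$. As $G_m$ is supported in the core, we obtain
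$$0=\dot\Gamma_m=\int[\mathcal N_b(\mathbf u)]_m\cdot\sigma_3\psi\;r\,dr .\tag{8.3}$$
Hence the functional in (8.3) is a linear combination of those in conditions 1 and 2. We show that this is impossible.

These functionals are differential in $b$, so their form (7.1) can be read off from $b=s^\sigma$. For this $b$, the first component of $\mathcal N_b(\mathbf u)$ is $\mathbf u_1^{\sigma+1}\mathbf u_2^\sigma$. Its coefficient of $\zeta^m$ has one term for each decomposition of $m$ into parts $\nu<m$, each labelled 1 or 2. If $a$ parts have label 1 and $a'$ have label 2, the term is a positive multiple of
$$\binom{\sigma+1}{a}\binom{\sigma}{a'}\,\phi^{2\sigma+1}\prod\frac{w_\nu^{(\text{label})}}{\phi}.$$
Outside the core, $w_\nu^{(1)}$ and $w_\nu^{(2)}$ are multiples of $K_\ell(\sqrt{1-\nu\cdot\lambda}\,r)$ and $K_\ell(\sqrt{1+\nu\cdot\lambda}\,r)$. By (H7), $\psi^{(1)}$ contains both Hankel functions of $\varkappa r$, where $\varkappa=\sqrt{m\cdot\lambda-1}$. Every term of the relation has $a_\iota=0$.

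The exponents with the smallest imaginary part are the following. From (8.3) we get
$$\alpha=-i\varkappa-1-\sum_{\text{parts}}\big(\sqrt{1\mp\nu\cdot\lambda}-1\big),$$
with the upper sign for label 1. From condition 2 we get $-i\varkappa-\sqrt{1+m\cdot\lambda}$. By our choice of $\lambda$, these numbers are all distinct. The exponents coming from condition 1 are real.

Decompose $m$ into unit vectors $e_j$. Label each $e_j$ by a component in which $\xi_j$ does not vanish outside the core. The corresponding term is nonzero. Its polynomial has only real roots, whereas $\alpha/2$ is not real. Lemma 7.1(b) gives the contradiction. ∎

*End of the proof of Proposition 1.3.* A nonzero test function vanishes on no open set. So Lemma 8.1 shows that $\mathcal T_i$ is dense in $\mathcal T_{i-1}$ at fixed $\omega$. This gives the first assertion.

Now undo the scaling. Each point of $\mathcal T_{i-1}$ has a neighbourhood parametrized by $\mathcal V\times J$, with $\mathcal V\subset\mathcal B$ open and $J$ a compact interval, on which (H$i$) can fail only where $\Gamma(\beta/\omega)=0$.

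Let $\mathcal V'$ be the set of $\beta\in\mathcal V$ for which $\omega\mapsto\Gamma(\beta/\omega)$ has no zero of infinite order in $J$. For $\beta\in\mathcal V'$ this function has finitely many zeros in $J$. The set $\mathcal V'$ is open. By analyticity, it contains every polynomial $\beta\in\mathcal V$ with $\Gamma(\beta/\omega_*)\ne0$, where $\omega_*\in J$ is fixed. So it is dense in $\mathcal V$, and $\mathcal V\setminus\mathcal V'$ is nowhere dense in $\mathcal B$.

By separability, countably many such neighbourhoods cover each $\mathcal T_{i-1}$, for $i=6,\dots,9$. Let $\mathcal G$ be the complement of the union of the closures of the corresponding sets $\mathcal V\setminus\mathcal V'$. By Baire's theorem $\mathcal G$ is a dense $G_\delta$. For $\beta\in\mathcal G$, only countably many triples lie in $\mathcal T\setminus\mathcal T_9$. ∎

Since $\mathcal T_9$ is open, the exceptional frequencies on a branch form a relatively closed set. With Theorem 1.2, this proves Theorem 1.1.
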